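\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{Q}[thm]{Question}
\newtheorem{sit}[thm]{Situation}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gmin}{g_{\min}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title[A genus bound for Shimura factors of Jacobians]{A genus bound for Hilbert modular and Shimura factors of Jacobians}
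\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14K12, 14G35; Secondary 14H40, 14T20.}
\keywords{Real multiplication, Shimura variety, Jacobian, isogeny factor}

\begin{abstract}
We prove that for every totally real field $F$ of sufficiently large degree $n$, all curves on a very general $n$-dimensional abelian variety with real multiplication by $F$ have geometric genus greater than $n^{(\log n)/36}$. An analogous bound holds for every noncompact simple Shimura variety of Hodge type, in terms of the corank of a boundary component. Both follow from a criterion involving only local monodromy. The proof rests on the fact that harmonic functions on a graph form a ring when they take values in the exterior algebra on the edge lengths. We show that on a small graph this ring has partitions of unity, which are incompatible with the theta divisor having positive degree.
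\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\cc$, except in a non-archimedean variant at the end of \S\ref{sec:special}.

Every abelian variety $A$ is a quotient of a Jacobian. Write $\gmin(A)$ for the least genus of a smooth projective curve whose Jacobian surjects onto $A$. If $A$ is simple, this is the least geometric genus of a curve on $A$. Osserman and Zahariuc \cite{OZ18} extended the Riemann--Hurwitz and Pl\"ucker formulas with a view to studying curves on varieties of higher dimension, and abelian varieties supply their main new example. On a principally polarized abelian $n$-fold, a curve of genus $g$ has $(g-1)n(n+1)!$ inflection points relative to the translates of the theta divisor, provided the number is finite. This leaves open the more basic question of which genera occur.

For a very general abelian $n$-fold, a count of moduli shows that $\gmin$ is at least quadratic in $n$. Sharper results of this order, and results in low dimension, are due to Pirola \cite{Pi95} and to Bardelli, Ciliberto and Verra \cite{BCV95}. Our concern is with special families, above all with the abelian $n$-folds having real multiplication by a totally real field of degree $n$. These depend on only $n$ moduli, so counting gives nothing beyond the trivial bound $\gmin\geq n$.

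Building on work of Hain \cite{Ha99}, de Jong and Zhang \cite{dJZ07} showed that the generic member of such a Hilbert modular family is not a Jacobian if $n>4$, and Bainbridge and M\"oller \cite{BM14} completed the case $n=4$. These are instances of the Coleman--Oort conjecture, of which a proof in large genus has recently been announced \cite{CO26}. That conjecture does not apply to isogeny factors, since the complementary factor is free to move in any way at all. We will show that for factors the genus must nevertheless exceed every fixed power of $n$.

The only feature of the family which we use is the way it degenerates, so we place ourselves in the following setting.

\begin{sit}\label{sit:basic}
Let $\mathcal A\to S$ be a polarized abelian scheme over a smooth variety, and $\bar S$ a smooth projective compactification of $S$ whose boundary has simple normal crossings. Let $p$ be a boundary point, and $H$ the first rational homology of a fiber near $p$. We assume that the monodromies around the boundary components through $p$ are unipotent and not all trivial, and we let $\fu\subseteq\operatorname{End}(H)$ be the $\qq$-span of their logarithms.
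\end{sit}

\begin{defn}\label{defn:girth}
The \emph{girth} of $\mathcal A$ at $p$ is
$$\min\{\dim_{\qq}\fu a : a\in H,\ \fu a\neq0\}.$$
\end{defn}

The name comes from families of Jacobians, where this number is at most the length of a shortest circuit in the dual graph of the limit curve. The Moore bound says that a trivalent graph without short circuits is large. Our main result is a version of it for isogeny factors.

\begin{thm}\label{thm:main}
There is an absolute constant $r_0$ with the following property. In Situation \ref{sit:basic}, if the girth at $p$ is at least $r\geq r_0$, then a very general fiber $A$ satisfies
$$\gmin(A)>r^{(\log r)/36}.$$
\end{thm}

At a cusp of a Hilbert modular variety the girth equals the dimension, which gives:

\begin{thm}\label{thm:hilbert}
Let $F$ be any totally real field of degree $n\geq r_0$, and let $A$ be a very general abelian $n$-fold with real multiplication by $F$. Then every curve on $A$ has geometric genus greater than $n^{(\log n)/36}$.
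\end{thm}

Thus a Hilbert modular variety swept out by isogeny factors of Jacobians of genus $g$ has dimension at most $\max\{r_0,\exp(6\sqrt{\log g})\}$, in place of the trivial bound $g$. No hypothesis is made on the discriminant of $F$, the polarization, or the degree of the isogeny.

For other Shimura varieties, define the \emph{corank} of a boundary component $D'$ of a Hermitian symmetric domain $D$ to be $\rank D-\rank D'$.

\begin{thm}\label{thm:shimura}
Let $S$ be a connected Shimura variety of Hodge type whose derived group is almost simple over $\qq$. Suppose that it has a rational boundary component of corank $r\geq r_0$. Then a very general abelian variety $A$ parametrized by $S$ satisfies $\gmin(A)>r^{(\log r)/36}$.
\end{thm}

If $S$ is noncompact and its adjoint group is the restriction of scalars of an absolutely simple group over $F$, then every proper rational boundary component has corank at least $[F:\qq]$. A zero-dimensional one has corank equal to the real rank.

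To prove Theorem \ref{thm:main}, we degenerate the curve and study a covering of its dual graph. The covering carries a pseudometric, defined by the rank of a matrix, in which all nontrivial deck transformations move points by at least $r$. Harmonic functions on it can be multiplied, provided they take values in the exterior algebra on the edge lengths. If the graph is small, then its growth is slow at some scale, and a dimension count produces harmonic bump functions. From these we assemble a partition of unity, and then an analogue of a theta function without zeros. This is impossible, because the theta divisor has positive degree on the curve.

\begin{rmk}
Several ingredients have precedents. Bainbridge and M\"oller \cite{BM12,BM14} study dual graphs at Hilbert modular cusps. The orthogonal decomposition in Situation \ref{sit:graph} is a rational form of the quadratic splittings of Engel, de Gaay Fortman and Schreieder \cite{EGFS25}, and our covering is akin to their Albanese graphs. Engel and Schreieder \cite{ES26} use polynomial test functions on those graphs to bound degrees of curves on very general principally polarized abelian varieties. Their obstruction concerns divisibility of the class of a curve, and does not bound its genus. The quasi-periodicity in Proposition \ref{prop:theta} is that of tropical theta functions \cite{MZ08}, and the harmonicity of a product of two coordinate functions is a form of the tropical Menelaus relation \cite{Mi17}.
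\end{rmk}

\subsection*{Conventions}
Varieties, including curves, are irreducible, apart from stable limits. A very general point is one outside a countable union of proper closed subvarieties. Logarithms of numbers are natural. Graphs may have loops and multiple edges. Each edge is taken with both orientations, written $e$ and $\bar e$, and $e$ runs from $o(e)$ to $t(e)$. A \emph{flow} is a function $a$ on oriented edges with $a(\bar e)=-a(e)$ and $\sum_{o(e)=x}a(e)=0$ at every vertex $x$. For a finite graph $\Gamma$, we identify $H_1(\Gamma,\qq)$ with the space of rational flows.

\section{Preliminaries}\label{sec:prelim}

We collect here the linear algebra which will produce our bump functions. Let $U$ be a real vector space of dimension $m$, and let $E=\bigoplus_kE^k$ be its exterior algebra. The first lemma says that a subspace of small codimension has long nonzero products.

\begin{lem}\label{lem:products}
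Let $s\leq m$, $k$ and $T$ be positive integers, and let $c\geq1$. Suppose that $J\subseteq E^k$ is a subspace of codimension at most $c\binom{m-s}{k}$, and that
$$k>\frac{2m\log c}{s}\qquad\text{and}\qquad Tk\leq\frac s2.$$
Then there are $T$ elements of $J$ with nonzero product.
\end{lem}

\begin{proof}
We first note that if $0\neq\gamma\in E^d$, then $\dim\gamma E^k\geq\binom{m-d}{k}$. Indeed, choose a basis $u_1,\dots,u_m$ and give $u_i$ the weight $2^i$, so that distinct monomials have distinct weights. Let $u_I$ be the heaviest monomial of $\gamma$. For $K$ disjoint from $I$, the heaviest monomial of $\gamma u_K$ is $u_{I\cup K}$, so these products are linearly independent.

Now let $\gamma$ be a nonzero product of fewer than $T$ elements of $J$, starting with the empty product. Its degree $d$ satisfies $d+k\leq s/2$, and hence
$$\binom{m-s}{k}\Big/\binom{m-d}{k}\leq\left(\frac{m-s}{m-d}\right)^k\leq\left(1-\frac{s}{2m}\right)^k<\frac1c.$$
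So $J$ has smaller codimension in $E^k$ than the kernel of multiplication by $\gamma$. It follows that $\gamma J\neq0$, and we conclude by induction.
\end{proof}

Let $V$ be a second finite-dimensional real vector space, and let $R=\bigwedge(U\oplus V)$, which contains $E$. Each $P\in\Hom(V,U)$ defines a homomorphism of graded algebras $\ev_P:R\to E$, equal to the identity on $U$ and to $P$ on $V$. For $\mathcal S\subseteq\Hom(V,U)$, we have the homogeneous two-sided ideal
$$I(\mathcal S)=\bigcap_{P\in\mathcal S}\ker\ev_P.$$
The ideals of two clusters which are far apart in rank are nearly comaximal, in the following sense.

\begin{lem}\label{lem:separate}
Let $s$ and $\nu$ be positive integers, and let $P_1,P_2\in\Hom(V,U)$ satisfy $\rank(P_1-P_2)\geq3s$. For $i=1,2$, let $\mathcal S_i$ be a set of at most $\nu$ maps $P$, each with $\rank(P-P_i)\leq s$. Then for every $k$, the subspace
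$$E^k\cap\big(I(\mathcal S_1)+I(\mathcal S_2)\big)$$
has codimension at most $\nu^2\binom{m-s}{k}$ in $E^k$.
\end{lem}

\begin{proof}
Choose $V_0\subseteq V$ of dimension $3s$ on which $P_1-P_2$ is injective, and a complement $U_0$ to $(P_1-P_2)V_0$ in $U$. Put
$$V_i=\{v-P_iv:v\in V_0\}\subseteq U\oplus V.$$
Since $(v-P_2v)-(v-P_1v)=(P_1-P_2)v$, we have $U\subseteq V_1+V_2+U_0$.

For $P\in\mathcal S_i$, the space $\ev_P(V_i)=(P-P_i)V_0$ has dimension at most $s$. The image of $\bigwedge^aV_i$ in $R/I(\mathcal S_i)$ therefore has dimension at most $\nu\binom sa$. Consequently the image of $E^k$ in $R/(I(\mathcal S_1)+I(\mathcal S_2))$ has dimension at most
\[\sum_{a+b+c=k}\nu\binom sa\cdot\nu\binom sb\cdot\binom{m-3s}{c}=\nu^2\binom{m-s}{k}.\qedhere\]
\end{proof}

\section{Harmonic functions}\label{sec:harmonic}

In this section we construct the ring of harmonic functions and prove that it has no periodic partition of unity. The combinatorial data which a degeneration will provide are as follows.

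\begin{sit}\label{sit:graph}
Let $\Gamma$ be a finite connected graph with $\nu$ vertices. Suppose that each edge has a length $\ell_e=\ell_{\bar e}$ in a finite-dimensional real vector space $U$, and define a symmetric $U$-valued form on $H_1(\Gamma,\qq)$ by
$$Q(a,b)=\tfrac12\sum_ea(e)b(e)\ell_e,$$
the sum running over oriented edges. We are given a decomposition
$$H_1(\Gamma,\qq)=W\oplus W',\qquad W\neq0,\qquad Q(W,W')=0,$$
and a positive integer $r$ such that for every nonzero $w\in W$, the real span of $Q(w,W)$ has dimension at least $r$.
\end{sit}

Put $V=W\otimes\rr$, and let $E$ and $R$ be as in \S\ref{sec:prelim}. Let $\pi$ be the projection onto $W$ along $W'$, and let $\Lambda=\pi(H_1(\Gamma,\zz))$. Fix a rooted spanning tree of $\Gamma$. Each oriented edge $e$ outside the tree closes up through the tree to a circuit $c_e$, and we put $c_e=0$ for edges of the tree. Write $\lambda_e=\pi(c_e)\in\Lambda$. Taking one orientation of each edge outside the tree, the $c_e$ form a basis of $H_1(\Gamma,\qq)$ with dual basis $a\mapsto a(e)$. Hence
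\begin{equation}\label{eq:trace}
\tfrac12\sum_e\lambda_e(e)=\operatorname{tr}\pi=\dim W.
\end{equation}

Let $\tilde\Gamma$ be the covering graph with vertices $(x,\lambda)$ and oriented edges $(e,\lambda)$, for $\lambda\in\Lambda$. The edge $(e,\lambda)$ runs from $(o(e),\lambda)$ to $(t(e),\lambda+\lambda_e)$, and its reverse is $(\bar e,\lambda+\lambda_e)$. The group $\Lambda$ acts freely by translation. We pull back lengths and flows from $\Gamma$ without change of notation.

To a vertex $(x,\lambda)$ we attach the linear map $V\to U$ given by
$$v\longmapsto Q(\lambda,v)+\sum v(e)\ell_e,$$
where the sum is over the path in the tree from the root to $x$. Denote by $P_y$ the map attached to a vertex $y$ of $\tilde\Gamma$. Since $Q(\lambda_e,v)=Q(c_e,v)$ by orthogonality, all edges $e$ and vertices $y$ of $\tilde\Gamma$ satisfy
\begin{equation}\label{eq:position}
P_{t(e)}(v)=P_{o(e)}(v)+v(e)\ell_e,\qquad P_{y+\lambda}=P_y+Q(\lambda,\cdot).
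\end{equation}

\begin{defn}
A \emph{harmonic function} $f$ of degree $k$ consists of values $f(x)\in E^k$ at the vertices of $\tilde\Gamma$ and an $E^{k-1}$-valued flow $f'$ on $\tilde\Gamma$, called the \emph{slope}, such that
\begin{equation}\label{eq:increment}
f(t(e))=f(o(e))+\ell_ef'(e)
\end{equation}
for every $e$. We write $\sO$ for the direct sum over $k$ of these spaces. The \emph{support} of $f$ is the set of vertices $x$ at which $f(x)\neq0$, or $f'(e)\neq0$ for some $e$ with $o(e)=x$.
\end{defn}

For real-valued functions, a product of two functions which are affine along an edge is quadratic. Here the quadratic term disappears, since $\ell_e\ell_e=0$.

\begin{prop}\label{prop:ring}
For $f_1$ of degree $k$, define $(f_1f_2)(x)=f_1(x)f_2(x)$ and
\begin{equation}\label{eq:leibniz}
(f_1f_2)'(e)=f_1'(e)f_2(o(e))+(-1)^kf_1(o(e))f_2'(e).
\end{equation}
This makes $\sO$ a graded-commutative algebra, containing $E$ as the constant functions of slope zero. Moreover:
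\begin{enumerate}
\item The support of $f_1f_2$ is contained in $\supp f_1\cap\supp f_2$, and contains no vertex $x$ with $f_1(x)=f_2(x)=0$.
\item Let $f\in\sO$, and let $Y$ be a set of vertices such that no vertex of $\supp f\smallsetminus Y$ is adjacent to $Y$. Then there is $f_Y\in\sO$, supported in $Y$, which has the same value and outgoing slopes as $f$ at each vertex of $Y$.
\item There is a homomorphism of $E$-algebras $R\to\sO$ under which $\psi\in R$ has value $\ev_{P_x}(\psi)$ at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $o(e)$ by $t(e)$ on the right of \eqref{eq:leibniz} changes it by
$$f_1'(e)\ell_ef_2'(e)+(-1)^k\ell_ef_1'(e)f_2'(e)=0,$$
as $f_1'(e)$ has degree $k-1$. So $(f_1f_2)'$ changes sign when $e$ is reversed. Its sum over the edges leaving a vertex vanishes, because those of $f_1'$ and $f_2'$ do. Multiplying the identities \eqref{eq:increment} for $f_1$ and $f_2$, and using $\ell_e\ell_e=0$, gives \eqref{eq:increment} for $f_1f_2$. Thus the product is harmonic. Introducing a new variable $\tau$ of degree one, the injection
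$$f\longmapsto\big(f(o(e))+\tau f'(e)\big)_e\in\prod_e\textstyle\bigwedge(\rr\tau\oplus U)$$
is multiplicative, which gives associativity and graded commutativity.

Statement (i) is immediate from \eqref{eq:leibniz}. For (ii), set the values and outgoing slopes equal to zero outside $Y$. Only an edge $e$ from $Y$ to its complement needs to be checked. There $f'(e)=0$ and $f(t(e))=0$ by hypothesis, and then $f(o(e))=0$ by \eqref{eq:increment}.

For (iii), each $v\in V$ defines by \eqref{eq:position} a harmonic function $h_v$ of degree one, with $h_v(x)=P_x(v)$ and $h_v'(e)=v(e)$. We extend $v\mapsto h_v$ to $R$ by the universal property of the exterior algebra.
\end{proof}

For $\lambda\in\Lambda$, let $f^\lambda$ be the translate of $f$, so that $f^\lambda(x)=f(x-\lambda)$. If $\phi\in\sO$ has finite support, then the locally finite sum
$$\Sigma\phi=\sum_{\lambda\in\Lambda}\phi^\lambda$$
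is a $\Lambda$-invariant harmonic function.

\begin{prop}\label{prop:theta}
Suppose that $\phi\in\sO$ has finite support, and that $\Sigma\phi$ is a constant $\beta\in E$. Then $\beta=0$.
\end{prop}

\begin{proof}
Consider the locally finite sum
$$\Theta=\sum_{\lambda\in\Lambda}\big(h_\lambda-\tfrac12Q(\lambda,\lambda)\big)\phi^\lambda\in\sO.$$
For $\mu\in\Lambda$ we have $h_\lambda^{-\mu}=h_\lambda+Q(\mu,\lambda)$. Replacing $\lambda$ by $\lambda+\mu$ in the sum and using the symmetry of $Q$, we obtain
$$\Theta^{-\mu}=\Theta+\big(h_\mu+\tfrac12Q(\mu,\mu)\big)\beta.$$
Taking slopes gives $\Theta'(e,\mu)=\Theta'(e,0)+\mu(e)\beta$ for every oriented edge $e$ of $\Gamma$. Since the reverse of $(e,0)$ is $(\bar e,\lambda_e)$, it follows that
$$\Theta'(e,0)+\Theta'(\bar e,0)=\lambda_e(e)\beta.$$
Now sum over all oriented edges of $\Gamma$. The left side sums to zero, by the flow condition at the vertices $(x,0)$. By \eqref{eq:trace}, the right side sums to $2(\dim W)\beta$.
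\end{proof}

\section{Growth}\label{sec:growth}

We now show that a graph as in Situation \ref{sit:graph} must be large, and then deduce Theorem \ref{thm:main}. The combinatorial statement is the following.

\begin{thm}\label{thm:graph}
There is an absolute constant $r_0\geq3$ such that in Situation \ref{sit:graph}, if $r\geq r_0$, then $\nu\geq2r^{(\log r)/36}$.
\end{thm}

We may assume that $\dim U=r$. Indeed, $W$ is countable, so a very general linear map $U\to\rr^r$ is surjective on the span of $Q(w,W)$ for every nonzero $w\in W$, and we may replace the lengths by their images.

For vertices of $\tilde\Gamma$, put
$$\delta(x,y)=\rank(P_x-P_y).$$
By \eqref{eq:position}, this is a $\Lambda$-invariant pseudometric, adjacent vertices have distance at most $1$, and $\delta(x,x+\lambda)\geq r$ for $\lambda\neq0$. We write $B(x,\rho)$ for the set of vertices at distance at most $\rho$ from $x$. A ball of radius less than $r/2$ meets each orbit at most once, so
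\begin{equation}\label{eq:ball}
|B(x,\rho)|\leq\nu\qquad\text{if }2\rho<r.
\end{equation}
We call a set of vertices \emph{$s$-separated} if distinct members have distance greater than $s$.

Fix positive integers $s_0$, $L$, $M$ and $k$, to be specified later. Put $s_j=9^js_0$, and assume that $s_L<r$. We define $\Lambda$-invariant sets $X_0\supseteq X_1\supseteq\dots\supseteq X_L$ by letting $X_0$ be the set of all vertices, and letting $X_{j+1}$ consist of those $x\in X_j$ for which $X_j\cap B(x,4s_j)$ contains an $s_j$-separated set of $M+1$ vertices.

\begin{lem}\label{lem:thick}
If $\nu<(M+1)^L$, then $X_L$ is empty.
\end{lem}

\begin{proof}
We claim that $|B(x,s_j/2)|\geq(M+1)^j$ for $x\in X_j$. This is clear for $j=0$. If $x\in X_{j+1}$, then $B(x,s_{j+1}/2)$ contains $M+1$ disjoint balls of radius $s_j/2$ centered in $X_j$, because $4s_j+s_j/2=s_{j+1}/2$. The claim follows by induction, and the case $j=L$ together with \eqref{eq:ball} gives the lemma.
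\end{proof}

Write $I(y,s)\subseteq R$ for the ideal of the set $\{P_x:x\in B(y,s)\}$. Let $J$ be the intersection of the subspaces
\begin{equation}\label{eq:J}
E^k\cap\big(I(y,s_j)+I(z,s_j)\big)
\end{equation}
of $E^k$, taken over all $j<L$ and all pairs $(y,z)$ with $\delta(y,z)=3s_j+1$.

\begin{lem}\label{lem:codim}
The codimension of $J$ in $E^k$ is at most $\nu^4\binom{r-s_0}{k}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:separate} and \eqref{eq:ball}, each space \eqref{eq:J} has codimension at most $\nu^2\binom{r-s_j}{k}\leq\nu^2\binom{r-s_0}{k}$. Translating $(y,z)$ by $\lambda$ changes the two ideals by an automorphism of $R$ fixing $E$, namely $v\mapsto v-Q(\lambda,v)$, so it does not change \eqref{eq:J}. We may thus restrict $y$ to $\nu$ representatives. Given $y$, the vertex $z$ lies in $B(y,4s_{L-1})$, which has at most $\nu$ elements, and $z$ determines $j$. So at most $\nu^2$ subspaces are being intersected.
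\end{proof}

The central step is the construction of partitions of unity. We remove the vertices of $X_j\smallsetminus X_{j+1}$ using bump functions of radius comparable to $s_j$.

\begin{prop}\label{prop:partition}
Suppose that $X_L$ is empty. Then every product of $3M^2L$ elements of $J$ equals $\Sigma\phi$ for some $\phi\in\sO$ of finite support.
\end{prop}

\begin{proof}
Write $f_1\sim f_2$ if $f_1-f_2=\Sigma\phi$ for some $\phi$ of finite support. This equivalence relation is preserved by multiplication by constants. We will prove the following for each $j<L$:
\begin{quote}
$(*)$ If $f\in\sO$ is invariant and supported in $X_j$, and $\beta$ is a product of $3M^2$ elements of $J$, then $\beta f$ is equivalent to an invariant function supported in $X_{j+1}$.
\end{quote}
Starting from $f=1$ and applying $(*)$ $L$ times gives the proposition, since a function with empty support is zero.

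Put $s=s_j$. Let $Y$ be maximal among the $\Lambda$-invariant $s$-separated subsets of $X_j\smallsetminus X_{j+1}$. Each orbit is $s$-separated, so by maximality the balls $B(y,s)$ with $y\in Y$ cover $X_j\smallsetminus X_{j+1}$. Since $y\notin X_{j+1}$, at most $M-1$ other points of $Y$ lie within distance $4s$ of a given $y\in Y$. None of them is in the orbit of $y$, as $4s<r$. Coloring the orbits greedily, we partition $Y$ into $M$ invariant $4s$-separated sets, some possibly empty.

It now suffices to treat one of these sets $Y'$ at a time. Given an invariant $f$ supported in $X_j$ and a product $\beta$ of $3M$ elements of $J$, we will find an invariant $\tilde f\sim\beta f$ with
\begin{equation}\label{eq:shrink}
\supp\tilde f\subseteq\supp f\smallsetminus\bigcup_{y\in Y'}B(y,s).
\end{equation}

Fix $y\in Y'$, and let $Z$ be the set of points of $X_j$ at distance exactly $3s+1$ from $y$. Since $3s+1\leq4s$ and $y\notin X_{j+1}$, a maximal $s$-separated subset $\{z_1,\dots,z_q\}$ of $Z$ has $q\leq M$. The balls $B(z_i,s)$ cover $Z$. Write $\beta=\gamma_1\cdots\gamma_M$, with each $\gamma_i$ a product of three elements of $J$. For $i\leq q$, the definition of $J$ gives
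$$\gamma_i\in\big(I(y,s)+I(z_i,s)\big)^3\subseteq I(y,s)^2+I(z_i,s)^2.$$
Choose $\psi_i\in I(z_i,s)^2$ congruent to $\gamma_i$ modulo $I(y,s)^2$, and put $\psi_i=\gamma_i$ for $i>q$. The product $\psi=\psi_1\cdots\psi_M$ satisfies
$$\psi-\beta\in I(y,s)^2,\qquad\psi\in I(z_i,s)^2\quad(1\leq i\leq q).$$

Regard $\psi$ as a harmonic function. By Proposition \ref{prop:ring}(i), the support of $\psi-\beta$ misses $B(y,s)$, and the support of $\psi$ misses $Z$. As $f$ is supported in $X_j$, the support of $\psi f$ contains no vertex at distance $3s+1$ from $y$. Every vertex outside $B(y,3s)$ and adjacent to it is at this distance. Proposition \ref{prop:ring}(ii) therefore provides the truncation
$$\phi_y=(\psi f)_{B(y,3s)}\in\sO.$$
It is supported in the finite set $\supp f\cap B(y,3s)$, and it has the same values and outgoing slopes as $\beta f$ on $B(y,s)$.

Let $\phi$ be the sum of the $\phi_y$ over a set of representatives for $Y'/\Lambda$, and put $\tilde f=\beta f-\Sigma\phi$. This function is invariant and supported in $\supp f$. Because $Y'$ is $4s$-separated, for each representative $y$ the only term of $\Sigma\phi$ whose support can meet $B(y,s)$ is $\phi_y$. So $\supp\tilde f$ misses $B(y,s)$, and \eqref{eq:shrink} follows by invariance.
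\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
For large $r$, take
$$s_0=\lceil r^{3/4}\rceil,\qquad M=\big\lfloor r^{1/4}(\log r)^{-2}\big\rfloor,\qquad k=\big\lceil r^{1/4}(\log r)^2\big\rceil,$$
and let $L$ be the largest integer with $9^Ls_0<r$. Then $L=\log r/(4\log9)+O(1)$, so that
\begin{equation}\label{eq:size}
L\log(M+1)=\left(\frac1{16\log9}+o(1)\right)(\log r)^2,
\end{equation}
where $35<16\log9<36$. All the estimates here depend only on $r$.

Suppose that $\nu<(M+1)^L$. By Lemma \ref{lem:thick} and Propositions \ref{prop:partition} and \ref{prop:theta}, every product of $T=3M^2L$ elements of $J$ vanishes. On the other hand, for large $r$ we have
$$\frac{2r\log(\nu^4)}{s_0}\leq\frac8{35}\,r^{1/4}(\log r)^2<k,\qquad Tk=O\!\left(\frac{r^{3/4}}{\log r}\right)\leq\frac{s_0}2.$$
By Lemma \ref{lem:codim}, we may apply Lemma \ref{lem:products} with $m=r$, $s=s_0$ and $c=\nu^4$. It gives a nonzero product of $T$ elements of $J$, a contradiction. Hence $\nu\geq(M+1)^L$, and the theorem follows from \eqref{eq:size}.
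\end{proof}

It remains to extract a graph from a family of curves.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Smooth projective curves together with a morphism to a fiber of $\mathcal A$ are parametrized by countably many varieties. On each of these, the dimension of the image of the Jacobian is constant. Discard the closures of the images of those which do not dominate $S$. If a remaining fiber is a quotient of a Jacobian of genus $g$, then by cutting down a dominating parameter space we obtain a generically finite dominant map $\rho:B\to S$, a smooth family of curves of genus $g$ over $B$, and a surjection from its relative Jacobian onto $\rho^*\mathcal A$. We have $g\geq2$, since $3\leq r\leq\dim H\leq2g$.

By stable reduction \cite[2.24]{dJ96} and resolution of singularities, we may replace $B$ by a generically finite cover so that the following hold. The variety $B$ is the complement of a simple normal crossings divisor in a smooth projective variety $\bar B$, the map $\rho$ extends to a morphism $\bar B\to\bar S$, and the curves extend to a stable family over $\bar B$.

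We first choose a point of $\bar B$ which sees all of $\fu$. Take algebraic local coordinates $z_1,\dots,z_d$ at $p$, with boundary $z_1\cdots z_m=0$, and let $N_1,\dots,N_m$ be the corresponding logarithms of monodromy. Let $\val$ be a monomial valuation of $\cc(S)$ for which the $\val(z_i)$ are positive and linearly independent over $\qq$. Extend it to the finite extension $\cc(B)$. Its residue field is $\cc$, so its center on $\bar B$ is a closed point $p'$ over $p$. If $t_1,\dots,t_b$ are local equations of the boundary components through $p'$, then
$$\rho^*z_i=(\text{unit})\cdot\prod_jt_j^{\,a_{ij}}\qquad(1\leq i\leq m).$$
Since $\val(z_i)=\sum_ja_{ij}\val(t_j)$, the matrix $(a_{ij})$ has rank $m$. The logarithms $\sum_ia_{ij}N_i$ of the monodromies of $\rho^*\mathcal A$ at $p'$ therefore span $\fu$.

Let $\Gamma$ be the dual graph of the stable curve over $p'$. It has at most $2g-2$ vertices. The node corresponding to an edge $e$ has a local equation $xy=\prod_jt_j^{\ell_{ej}}$, with exponents nonnegative and not all zero. Put $\ell_e=(\ell_{ej})_j\in U=\rr^b$, and let $Q=(Q_j)_j$ be the resulting form on $H_1(\Gamma,\qq)$. Then $\sum_jQ_j$ is positive definite.

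Let $C$ be a smooth fiber near $p'$. Intersecting with the vanishing cycles gives a surjection $H_1(C,\qq)\to H_1(\Gamma,\qq)$, which we write $a\mapsto\bar a$. By the Picard--Lefschetz formula, the logarithm $N_j'$ of the monodromy of $H_1(C,\qq)$ around $t_j=0$ satisfies
\begin{equation}\label{eq:PL}
\langle N_j'a,a'\rangle=\pm Q_j(\bar a,\bar a'),
\end{equation}
where $\langle\, ,\rangle$ is the intersection form and the sign is universal.

The kernel $H'$ of $H_1(C,\qq)\to H$ is the homology of an abelian subvariety of the Jacobian, so the intersection form is nondegenerate on it. Identifying its orthogonal complement with $H$, we get an orthogonal decomposition $H_1(C,\qq)=H\oplus H'$, invariant under monodromy. Let $W$ and $W'$ be the images of $H$ and $H'$ in $H_1(\Gamma,\qq)$. They span it, and they are orthogonal for $Q$ by \eqref{eq:PL}. They meet in zero because $\sum_jQ_j$ is definite.

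Finally, the restrictions of the $N_j'$ to $H$ span $\fu$, and the intersection form is nondegenerate on $H$. So \eqref{eq:PL} gives
$$\dim_{\qq}Q(\bar a,W)=\dim_{\qq}\fu a\qquad(a\in H).$$
As $Q(\bar a,W)\subseteq\qq^b$, this is also the dimension of its real span. In particular $W\neq0$, since $\fu\neq0$. If $\bar a\neq0$, then $Q(\bar a,\bar a)\neq0$, so this dimension is positive and hence at least $r$. We are therefore in Situation \ref{sit:graph}, and Theorem \ref{thm:graph} gives $2g-2\geq2r^{(\log r)/36}$.
\end{proof}

\section{Special cases}\label{sec:special}

We now bound the girth at the cusps of Shimura varieties, proving Theorems \ref{thm:hilbert} and \ref{thm:shimura}, and then give explicit examples in every characteristic.

Since $\gmin$ is an isogeny invariant and level structures play no role, we may take $S=\Pi\backslash D$, where $\Pi$ is a neat arithmetic subgroup of a connected semisimple $\qq$-group $G\subseteq\operatorname{Sp}(H)$. Given a proper rational boundary component $D'$, let $\mathbf P\subseteq G$ be the parabolic subgroup normalizing it. We use the following part of the theory of toroidal compactifications \cite[Chapter III, \S\S5--7, and Chapter IV, \S2]{AMRT10}. There is a smooth projective compactification with simple normal crossings boundary, and a point $p$ of it, attached to a cone of maximal dimension for $D'$, at which $\fu$ is the Lie algebra of the center of the unipotent radical of $\mathbf P$.

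\subsection*{Hilbert modular varieties}
Let $F$ be totally real of degree $n$, with ring of integers $\mathfrak o$, embedded in $\rr^n$ in the usual way. Up to isogeny, the abelian $n$-folds with real multiplication by $F$ are the quotients $\cc^n/(\mathfrak o+\mathfrak o\tau)$, with $\tau$ in a product of $n$ upper half planes. A very general one has endomorphism algebra $F$, and so is simple.

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Here $G=\operatorname{Res}_{F/\qq}\operatorname{SL}_2$ and $H=F^2$. At the cusp $\infty$, the space $\fu$ consists of the maps $(x,y)\mapsto(\alpha y,0)$ with $\alpha\in F$. Thus $\fu\cdot(x,y)$ is zero if $y=0$, and is $F\oplus0$ otherwise. The girth is therefore $n$. By simplicity, the Jacobian of the normalization of any curve on $A$ surjects onto $A$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection*{Shimura varieties of Hodge type}
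Suppose that $G$ is almost simple over $\qq$, and that $D'$ has corank $r$. We need one more standard fact \cite[Chapter III, \S\S3--4]{AMRT10}. The strongly orthogonal roots defining $D'$ give $r$ commuting copies of $\mathfrak{sl}_2(\rr)$ in the Lie algebra $\mathfrak g_\rr$. Each lies in a single absolutely simple factor, and their raising operators $N_1,\dots,N_r$ belong to $\fu_\rr$.

\begin{proof}[Proof of Theorem \ref{thm:shimura}]
By Theorem \ref{thm:main}, it is enough to show that $\dim\fu a\geq r$ whenever $a\in H$ and $\fu a\neq0$.

The logarithm of the unipotent monodromy of a one-parameter degeneration of abelian varieties has square zero. This applies to all positive integral combinations of the commuting logarithms at $p$, so the product of any two elements of $\fu$ is zero on $H$. Decompose $H_\cc$ into irreducible representations of the product of the $r$ copies of $\mathfrak{sl}_2$. Each is a tensor product, and since $N_iN_j=0$, it has at most one nontrivial factor. Hence the sum of the images of the $N_i$ is direct.

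Write $\mathfrak g_\cc=\bigoplus_\sigma\mathfrak g^\sigma$ as a sum of simple factors. Correspondingly $\fu_\cc=\bigoplus_\sigma\fu^\sigma$. The group $\operatorname{Aut}(\cc)$ permutes these summands transitively and fixes $a$, so $\fu^\sigma a\neq0$ for every $\sigma$. Each $\fu^\sigma$ is irreducible under $\mathbf P(\cc)$. Indeed, a highest weight vector in it for a Levi subgroup is also killed by the nilradical, and so is a highest root vector of $\mathfrak g^\sigma$.

It follows that the conjugates of $N_i$ under $\mathbf P(\cc)$ span the summand $\fu^\sigma$ containing $N_i$. The condition $hN_ih^{-1}a\neq0$ therefore defines a nonempty Zariski open subset of the connected group $\mathbf P(\cc)$. Choose $h$ satisfying it for every $i$. The $r$ vectors $hN_ih^{-1}a\in\fu_\cc a$ are then nonzero, and they lie in subspaces whose sum is direct. Thus $\dim_\qq\fu a=\dim_\cc\fu_\cc a\geq r$.
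\end{proof}

In particular every $\fu^\sigma$ is nonzero, so each simple factor contributes to the corank. This justifies the inequality $r\geq[F:\qq]$ stated in the introduction.

\subsection*{Non-archimedean fields}
Let $K$ be an algebraically closed field of any characteristic, complete for a nontrivial valuation $\val:K^*\to\rr$. Over such a field, Theorem \ref{thm:graph} applies to individual abelian varieties.

\begin{prop}\label{prop:nonarch}
Let $A$ be a nonzero abelian variety over $K$ with a uniformization $(K^*)^n/\Omega$. Suppose that for every $\omega\in\Omega$ other than the identity, the valuations of the coordinates of $\omega$ span a $\qq$-vector space of dimension at least $r\geq r_0$. Then every curve on $A$ has geometric genus greater than $r^{(\log r)/36}$.
\end{prop}

\begin{proof}
Let $C$ be the normalization of such a curve, and $g$ its genus. There is an isogeny $A_1\times A_2\to\operatorname{Jac}C$ under which the principal polarization pulls back to a product polarization, and such that $A_1\neq0$ maps to $A$ with finite kernel. Uniformization is functorial \cite{BL91}, so $A_1$ is also totally degenerate. Its rational period lattice $W$ embeds in $\Omega\otimes\qq$, and every rational character of its torus extends to $(K^*)^n$. In particular $g\geq\dim A_1\geq r\geq3$.

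Let $\Gamma$ be the dual graph of the stable reduction of $C$, with the real edge lengths of the skeleton. The period lattice of $\operatorname{Jac}C$, with the real-valued pairing given by its polarization, is $H_1(\Gamma,\zz)$ with the edge length pairing $Q$ \cite{BR15}. The isogeny thus gives an orthogonal decomposition $H_1(\Gamma,\qq)=W\oplus W'$. The polarization identifies $W$ with the space of rational characters of the torus of $A_1$. So for $w\in W$, the space $Q(w,W)\subseteq\rr$ is the $\qq$-span of the valuations of the coordinates of $w$.

Let $U_0\subseteq\rr$ be the $\qq$-span of the edge lengths, and regard the lengths as elements of $U=U_0\otimes_\qq\rr$. We are then in Situation \ref{sit:graph}, with $\nu\leq2g-2$, and Theorem \ref{thm:graph} applies.
\end{proof}

\begin{exmp}
Let $K$ be the field of Hahn series in $t$ with real exponents over any algebraically closed field. Let $F$ be totally real of degree $n\geq r_0$, with embeddings $\sigma_1,\dots,\sigma_n$. Choose positive reals $y_1,\dots,y_n$ linearly independent over the algebraic numbers, and put $\chi(x)=\sum_iy_i\sigma_i(x)$. Then $\chi:F\to\rr$ is injective, and the form $\chi(xx')$ is positive definite. The quotient of $\Hom(\mathfrak o,K^*)$ by the homomorphisms $x\mapsto t^{\chi(\alpha x)}$, for $\alpha\in\mathfrak o$, is therefore an abelian variety with real multiplication by $\mathfrak o$. For $\alpha\neq0$, the space $\chi(\alpha F)$ has dimension $n$. So every curve on this abelian variety has genus greater than $n^{(\log n)/36}$.
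\end{exmp}

\section{Discussion of the hypotheses}

We end by describing the limits of our results. First, neither the girth nor the restriction to very general members can be dispensed with.

\begin{exmp}
For the universal Jacobian of genus $g$, near a stable curve whose dual graph is trivalent and $3$-edge-connected, the space $\fu$ has dimension $3g-3$, while every fiber has $\gmin=g$. So the girth in Theorem \ref{thm:main} cannot be replaced by the number of independent monodromies.
\end{exmp}

\begin{exmp}
For each odd prime $\ell$, Tautz, Top and Verberkmoes \cite{TTV91} give a one-parameter family of curves of genus $n=(\ell-1)/2$ whose Jacobians have real multiplication by $\qq(\zeta_\ell+\zeta_\ell^{-1})$. Thus a Hilbert modular variety can contain curves along which $\gmin=n$, although its very general member has superpolynomial $\gmin$.
\end{exmp}

Second, we do not determine the true order of growth. Every abelian $n$-fold is isogenous to one with a principal polarization $\theta$. Intersecting $n-1$ general members of $|3\theta|$ gives $\gmin\leq1+\frac12\,3^n(n-1)\,n!$, which is far above our lower bound.

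\begin{Q}
For a very general abelian $n$-fold with real multiplication by a field of degree $n$, does $\gmin$ grow exponentially in $n$, uniformly in the field?
\end{Q}

Finally, the proof needs a cusp, and it gives no information on compact Shimura varieties. This suggests the following version of the Coleman--Oort problem for isogeny factors.

\begin{Q}
Let $S$ be a compact Shimura variety of Hodge type whose derived group is almost simple over $\qq$. Must $\gmin$ of a very general member grow faster than every power of the real rank?
\end{Q}

\begin{thebibliography}{AMRT10}

\bibitem[AMRT10]{AMRT10} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem[BCV95]{BCV95} F. Bardelli, C. Ciliberto and A. Verra, \emph{Curves of minimal genus on a general abelian variety}, Compositio Math. \textbf{96} (1995), 115--147.

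\bibitem[BL91]{BL91} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991), 653--698.

\bibitem[BM12]{BM12} M. Bainbridge and M. M\"oller, \emph{The Deligne--Mumford compactification of the real multiplication locus and Teichm\"uller curves in genus 3}, Acta Math. \textbf{208} (2012), 1--92.

\bibitem[BM14]{BM14} M. Bainbridge and M. M\"oller, \emph{The locus of real multiplication and the Schottky locus}, J. Reine Angew. Math. \textbf{686} (2014), 167--186.

\bibitem[BR15]{BR15} M. Baker and J. Rabinoff, \emph{The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves}, Int. Math. Res. Not. (2015), 7436--7472.

\bibitem[CO26]{CO26} \emph{On the Coleman--Oort conjecture}, preprint (2026), arXiv:2612.29287.

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

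\bibitem[dJZ07]{dJZ07} A. J. de Jong and S.-W. Zhang, \emph{Generic abelian varieties with real multiplication are not Jacobians}, in Diophantine geometry, CRM Series 4, Ed. Norm., Pisa, 2007, 165--172.

\bibitem[EGFS25]{EGFS25} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, preprint (2025), arXiv:2507.15704.

\bibitem[ES26]{ES26} P. Engel and S. Schreieder, \emph{On the degree of subvarieties on abelian varieties}, preprint (2026), arXiv:2606.31894.

\bibitem[Ha99]{Ha99} R. Hain, \emph{Locally symmetric families of curves and Jacobians}, in Moduli of curves and abelian varieties, Aspects Math. E33, Vieweg, 1999, 91--108.

\bibitem[Mi17]{Mi17} G. Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. \textbf{219} (2017), 135--180.

\bibitem[MZ08]{MZ08} G. Mikhalkin and I. Zharkov, \emph{Tropical curves, their Jacobians and theta functions}, in Curves and abelian varieties, Contemp. Math. 465, Amer. Math. Soc., 2008, 203--230.

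\bibitem[OZ18]{OZ18} B. Osserman and A. Zahariuc, \emph{A Riemann--Hurwitz--Pl\"ucker formula}, arXiv preprint (2018).

\bibitem[Pi95]{Pi95} G. P. Pirola, \emph{Abel--Jacobi invariant and curves on generic abelian varieties}, in Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 237--250.

\bibitem[TTV91]{TTV91} W. Tautz, J. Top and A. Verberkmoes, \emph{Explicit hyperelliptic curves with real multiplication and permutation polynomials}, Canad. J. Math. \textbf{43} (1991), 1055--1064.

\end{thebibliography}

\end{document}
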